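\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\PB}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\ii}{\mathrm i}
\newcommand{\tO}{\widetilde O}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{An Asymptotic Formula for the Number of Magic and Multimagic Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express the number of magic squares with entries $1,\dots,n^2$ through the return probability of a lattice walk, and show by Fourier inversion that it is asymptotic to $(n^2)!\,(n/e)(6/(\pi n^5))^n$. More generally, we count the squares that stay magic when their entries are raised to each of the powers $1,\dots,K$, uniformly for $K\le(\log n)/1000$. It follows that the divisibility conditions for such a square are sufficient once $n\ge C^K$, where $C$ is an absolute constant. The exponential dependence on $K$ cannot be avoided. The approach is modeled on Montgomery's enumeration of block design incidence matrices.
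\end{abstract}

\section{Introduction}

This paper concerns two old questions: how many magic squares there are, and for which orders a magic square can remain magic when its entries are squared, cubed, and so on. We answer both for large orders without constructing a single square. The idea, which we take from Montgomery's work on block designs \cite{montgomery} and which he adapted from de Launey and Levin \cite{dll}, is to identify the objects with the paths of a lattice walk that end at the origin. The probability of such a path is then found by integrating the characteristic function around the set where its modulus is $1$.

\begin{defn}
The \emph{lines} of an $n\times n$ array are its rows, its columns and its two main diagonals. An array containing each of $1,\dots,n^2$ once is a \emph{$K$-multimagic square of order $n$} if, for each $k=1,\dots,K$, the sum of the $k$th powers of the entries is the same on all $2n+2$ lines. We write $M_K(n)$ for the number of these arrays, with rotations and reflections counted separately.
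\end{defn}

The cases $K=1,2,3$ are the magic, bimagic and trimagic squares. Subtracting $1$ from every entry does not affect the definition, so we put $N=n^2$ and take the entries from $V=\{0,\dots,N-1\}$. Since the rows partition $V$, the sum of $\binom xk$ over the entries $x$ of any line must be $\binom N{k+1}/n$ for $k\le K$. A necessary condition for existence is therefore
\begin{equation}\label{adm}
n\ \Big|\ \binom{n^2}{j}\qquad\text{for } 2\le j\le K+1 .
\end{equation}
We call such $n$ \emph{$K$-admissible}. If $p$ is prime, $a\ge1$ and $p^a$ exactly divides $n$, then $\binom{n^2}j$ has $p$-adic valuation $2a-v_p(j)$ for $1\le j\le p^{2a}$. So \eqref{adm} says that $p^{a+1}>K+1$ for every such $p^a$. There is no restriction when $K\le2$, and for $3\le K\le6$ the condition is $n\not\equiv2\pmod4$.

The enumeration problem goes back to Fr\'enicle de Bessy, whose list of the $880$ magic squares of order $4$ (up to the eight symmetries) appeared in 1693. Computers have since given $275305224$ for order $5$ and about $1.775\times10^{19}$ for order $6$. For larger orders there are Monte Carlo estimates; see \cite{pw,kk} for these and for the history. There are also rigorous results on related problems in which the set of entries is not prescribed, with either the order fixed \cite{bz} or repeated entries allowed \cite{cm}. We know of no earlier proof of an asymptotic formula for $M_1(n)$.

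The existence problem has been studied mainly by explicit construction, and for $K\le2$ we claim nothing new about it. Derksen, Eggermont and van den Essen \cite{dee} showed that $K$-multimagic squares exist for every $K$. Zhang, Chen and Lei \cite{zcl} obtained all orders $q^K$ with $q\ge2K-1$ a prime power. For general $K$, the constructions we know of reach only orders of special multiplicative shape, the least of which is $K^{(1+o(1))K}$. The circle method has produced multimagic squares \cite{flores} and magic squares of powers \cite{ry} of every large order, but their entries are large unspecified integers rather than $1,\dots,n^2$.

Our main result is the following. Here $P_k$ is the Legendre polynomial with $P_k(1)=1$, and logarithms are natural.

\begin{thm}\label{main}
Let $1\le K\le(\log n)/1000$, let $n$ be $K$-admissible, and put
\[
D=\prod_{k=1}^K\frac{(k!)^2\prod_{j=1}^k(n^4-j^2)}{(2k)!\,(2k+1)!},\qquad
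B_K=\sum_{a,b,c=1}^K(2a+1)(2b+1)(2c+1)\left(\frac12\int_{-1}^1P_aP_bP_c\right)^2 .
\]
Then, with an absolute implied constant,
\[
M_K(n)=\left[1+O(n^{-1/5})\right]\frac{(n^2)!\;n^K\,e^{-K-B_K/6}}{\left((2\pi n)^KD\right)^n}.
\]
\end{thm}

For instance $B_1=0$ and $B_2=688/245$.

\begin{cor}\label{count}
The number of magic squares of order $n$ is
\[
M_1(n)=\left[1+O(n^{-1/5})\right](n^2)!\;\frac ne\left(\frac6{\pi n^5}\right)^n .
\]
\end{cor}

\begin{cor}\label{exist}
There is an absolute constant $C$ such that, for every $K\ge1$ and every $n\ge C^K$, a $K$-multimagic square of order $n$ exists if and only if $n$ is $K$-admissible. No constant $C<2$ has this property.
\end{cor}

Thus trimagic squares exist for all large $n\not\equiv2\pmod 4$, and the least order $n>1$ of a $K$-multimagic square is $e^{O(K)}$. The last assertion of Corollary \ref{exist} shows that the range of $K$ in Theorem \ref{main} is best possible apart from the constant $1/1000$. As a check on Corollary \ref{count}, the ratio of $M_1(n)$ to the main term is about $0.91$ for $n=5$ and $0.79$ for $n=6$. The estimates in \cite{kk} give about $0.87$ for $n=10$ and $0.97$ for $n=30$.

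We now describe the walk. Let $\cL$ be the set of lines, and let $\E_x$ denote the average over $x\in V$. Let $\cP$ be the $K$-dimensional space of real polynomials $f$ of degree at most $K$ with $\E_xf=0$. It carries the inner product $\langle f,g\rangle=\E_xfg$ and the norm $|f|=\langle f,f\rangle^{1/2}$. The polynomials
\[
b_k(x)=\binom xk-\frac1N\binom N{k+1}\qquad(1\le k\le K)
\]
are a basis of $\cP$. They generate a lattice $\Gamma$, which consists of the integer-valued polynomials of degree at most $K$ with their means subtracted.

\begin{defn}
List the cells of the array as $c_1,\dots,c_N$, and let $\sigma$ be a uniformly random bijection from the cells to $V$. The walk $Y_0,\dots,Y_N$ has coordinates
\[
Y_t(\ell,k)=\sum_{h\le t,\ c_h\in\ell}b_k(\sigma(c_h))\qquad(\ell\in\cL,\ 1\le k\le K).
\]
\end{defn}

The array $\sigma$ is $K$-multimagic exactly when $Y_N=0$. When $n$ is $K$-admissible, which we assume until Section \ref{S:proof}, the vector $Y_N$ has integer coordinates. For $\theta=(\theta_\ell)\in\cP^{\cL}$ and a cell $c$, put $\theta_c=\sum_{\ell\ni c}\theta_\ell$. If each $\theta_\ell$ is written in the basis $b_k$, the characteristic function of $Y_N$ becomes
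\[
\Phi(\theta)=\E\exp\Big(\ii\sum_c\theta_c(\sigma(c))\Big).
\]
It is a function on $\T^{\cL}$, where $\T=\cP/2\pi\Gamma$. With $\mu$ the Haar probability measure, Fourier inversion gives
\begin{equation}\label{inv}
\frac{M_K(n)}{N!}=\PB(Y_N=0)=\int_{\T^{\cL}}\Phi\ud\mu .
\end{equation}

As in \cite{montgomery}, the set on which $|\Phi|=1$ has positive dimension, and the main term comes from a tube around it. There are three further difficulties.
\begin{itemize}
\item The steps are drawn without replacement, so $\Phi$ is a permanent rather than a power. We expand it using a zero-free region due to Barvinok \cite{barvinok}.
\item The dimension grows with $n$. Our treatment of points with a few large coordinates follows the pattern of McKay and Wormald \cite{mw}. See \cite{klp,davis} for other Fourier counts of designs in growing dimension.
\item For $K$ of order $\log n$, the integral over the tube has too much cancellation for a direct estimate. We remove the oscillation by a quadratic shift of contour, a device from the saddle point method.
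\end{itemize}

Section \ref{S:char} contains the basic estimates for $\Phi$ and identifies its maximal set. Section \ref{S:split} divides the integral \eqref{inv} into three parts. Two of them are bounded in Section \ref{S:far}, and the third is evaluated in Section \ref{S:near}. Section \ref{S:det} shows that $D$ is the Gram determinant of $\Gamma$, and Section \ref{S:proof} proves the theorem and its corollaries.

In Sections \ref{S:char}--\ref{S:det} we assume that $1\le K\le(\log n)/1000$ and that $n$ exceeds a suitable absolute constant. The notation $\tO(X)$ means $O(X(\log n)^{A})$ with $A$ and the implied constant absolute. In particular, it absorbs any fixed power of $K$.

\section{The Size of the Characteristic Function}\label{S:char}

We first record a convenient basis of $\cP$.

\begin{lemma}\label{basis}
The space $\cP$ has an orthonormal basis $p_1,\dots,p_K$ such that $\sum_kp_k(x)^2\le(K+1)^2$ on $V$ and
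\[
B:=\sum_{a,b,c=1}^K(\E_x\,p_ap_bp_c)^2=B_K+\tO(1/N).
\]
Consequently $\max_{x\in V}|f(x)|\le(K+1)|f|$ for all $f\in\cP$, and $B=\tO(1)$.
\end{lemma}

\begin{proof}
For $0\le k\le K$ put $L_k(x)=\sqrt{2k+1}\,P_k((2x+1)/N-1)$. On $[-1,1]$ we have $|P_k|\le1$ and $|P_k'|\le k^2$. Hence the average over $V$ of a product of at most three of the $L_k$ is a Riemann sum within $\tO(1/N)$ of the corresponding integral. In particular, the Gram matrix of the $L_k$ is $I+\tO(1/N)$. The Gram--Schmidt process, started from $L_0=1$, therefore yields $p_k=L_k+\tO(1/N)$ uniformly on $V$. Both assertions follow, since $\sum_{k=1}^K(2k+1)=(K+1)^2-1$. The bound on $f(x)$ is then the Cauchy--Schwarz inequality.
\end{proof}

For $f\in\T$, let $\|f\|$ be the least norm of a representative of $f$ in $\cP$. We fix
\[
\varepsilon=\frac1{200(K+1)^2\,16^{K+1}} .
\]
Our assumption on $K$ gives $\varepsilon\ge n^{-0.003}$. The next lemma says that a polynomial far from $2\pi\Gamma$ cannot be nearly constant modulo $2\pi$ on most of $V$. Its proof uses self-correction by finite differences, as in polynomial testing \cite{rs}.

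\begin{lemma}\label{osc}
Let $f\in\cP$, and let $V'\subset V$ satisfy $|V\setminus V'|\le\varepsilon N$. If $(x,y)$ is a uniformly random pair of distinct elements of $V'$, then
\[
\E\left|\cos\frac{f(x)-f(y)}2\right|\le\exp\left(-\varepsilon\min\{1,\|f\|^2\}\right).
\]
\end{lemma}

\begin{proof}
Let $d(t)$ be the distance from $t$ to $2\pi\Z$. Let $\tau^2$ be the average of $d(f(x)-f(y))^2$ over all of $V'\times V'$; the average over distinct pairs is at least as large. Put $\beta=1/(10(K+1)^2)$ and $\tau_0=4^{-K-1}\sqrt\beta$, so that $\varepsilon=\tau_0^2/20\le\beta$. Since
\[
|\cos(t/2)|\le1-\tfrac12\sin^2(t/2)\le1-d(t)^2/20,
\]
it is enough to prove that $\tau\ge\tau_0\min\{1,\|f\|\}$. We may assume $\tau\le\tau_0$.

Choose $y_0\in V'$ for which the average of $d(f(x)-f(y_0))^2$ over $x\in V'$ is at most $\tau^2$. For $x\in V$, let $g(x)\in[-\pi,\pi)$ be congruent to $f(x)-f(y_0)$ modulo $2\pi$. Call $x$ \emph{good} if $x\in V'$ and $|g(x)|\le\tau/\sqrt\beta$. By Markov's inequality, at most $2\beta N$ elements of $V$ are not good.

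Fix any $x\in V$. There are at least $\lfloor(N-1)/(2K+2)\rfloor$ nonzero integers $h$ for which $x+h,\dots,x+(K+1)h$ all lie in $V$. At most $2\beta N(K+1)=N/(5K+5)$ of these progressions contain an element that is not good, so one of them is entirely good. The $(K+1)$st difference of $f$ along it vanishes, and so
\[
g(x)\equiv\sum_{j=1}^{K+1}(-1)^{j+1}\binom{K+1}jg(x+jh)\pmod{2\pi}.
\]
Thus $|g(x)|\le2^{K+1}\tau/\sqrt\beta$ for every $x\in V$.

The $(K+1)$st differences of $g$ with step $1$ lie in $2\pi\Z$, and they have modulus at most $4^{K+1}\tau/\sqrt\beta\le1$. They therefore vanish, and $g$ agrees on $V$ with a polynomial of degree at most $K$. The polynomial $(f-f(y_0)-g)/2\pi$ takes integer values on $V$, hence on $\Z$. It follows that $g-\E_xg$ represents the same point of $\T$ as $f$, whence $\|f\|\le\max_V|g(x)|\le\tau/\tau_0$.
\end{proof}

We apply this through the standard device of exchanging entries within pairs of cells. For a set $C'$ of cells and a set $V'\subset V$ of the same size, let
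\[
\Phi_{C',V'}(\theta)=\E\exp\Big(\ii\sum_{c\in C'}\theta_c(\sigma'(c))\Big),
\]
where $\sigma':C'\to V'$ is a uniformly random bijection. Its modulus depends only on the image of $\theta$ in $\T^{\cL}$. It equals $1$ when $C'$ is empty.

\begin{lemma}\label{switch}
Let $e_1,e_1',\dots,e_t,e_t'$ be distinct cells outside $C'$, with $2t\le\varepsilon N$. Then
\[
|\Phi(\theta)|\le\exp\Big(-\varepsilon\sum_{h=1}^t\min\{1,\|\theta_{e_h}-\theta_{e_h'}\|^2\}\Big)\max_{V'}|\Phi_{C',V'}(\theta)| .
\]
\end{lemma}

\begin{proof}
Put $f_h=\theta_{e_h}-\theta_{e_h'}$. Condition on the unordered pairs $\{\sigma(e_h),\sigma(e_h')\}$, on the set $\sigma(C')$, and on the entries of all other cells. The orders within the $t$ pairs and the restriction of $\sigma$ to $C'$ are then uniform and independent. Hence
\[
|\Phi(\theta)|\le\max_{V'}|\Phi_{C',V'}(\theta)|\cdot\E\prod_{h=1}^t\left|\cos\frac{f_h(\sigma(e_h))-f_h(\sigma(e_h'))}2\right| .
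\]
To bound the last expectation, expose the pairs one at a time and apply Lemma \ref{osc} to the set of entries not yet used.
\end{proof}

Let $\Lambda\subset\T^{\cL}$ be the subgroup on which all row coordinates are equal, all column coordinates are equal, and both diagonal coordinates are zero.

\begin{prop}\label{maxset}
The function $\Phi$ is invariant under translation by $\Lambda$, and $|\Phi(\theta)|=1$ if and only if $\theta\in\Lambda$.
\end{prop}

\begin{proof}
Adding the same $f\in\cP$ to every row, or to every column, changes $\sum_c\theta_c(\sigma(c))$ by $\sum_{x\in V}f(x)=0$. This proves the invariance, and shows that $\Phi=1$ on $\Lambda$. If $|\Phi(\theta)|=1$, then Lemma \ref{switch} with $t=1$ shows that all the $\theta_c$ are equal in $\T$. Comparing off-diagonal cells in a common column shows that the row coordinates agree, and likewise for the columns. Comparing a cell on just one diagonal with an off-diagonal cell then shows that the diagonal coordinates vanish.
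\end{proof}

Near $\Lambda$ we need an expansion instead of a bound. We use the following theorem of Barvinok \cite{barvinok}: \emph{a complex square matrix whose entries all lie within $0.195$ of $1$ has nonzero permanent.}

\begin{lemma}\label{perm}
Let $m\ge4$. Let $(a(c,x))$ be a complex $m\times m$ matrix with zero row and column sums and with entries of modulus at most $\delta$, where $0<\delta\le1/12$. Put $s(x)=\sum_ca(c,x)^2$ and, with $\E_x$ here denoting the average over the $m$ columns,
\begin{gather*}
Q_2=\sum_c\E_xa(c,x)^2,\qquad Q_3=\sum_c\E_xa(c,x)^3,\\
Q_4=\sum_c\E_xa(c,x)^4-3\sum_c\big(\E_xa(c,x)^2\big)^2-\frac3m\big(\E_xs^2-(\E_xs)^2\big).
\end{gather*}
If $S=\sum_ca(c,\sigma(c))$ for a uniformly random permutation $\sigma$, then
\[
\E e^{\ii S}=\exp\left(-\frac{Q_2}2-\frac{\ii Q_3}6+\frac{Q_4}{24}+O(\delta^2+m\delta^5)\right).
\]
Moreover $|Q_4|\le10\sum_c\max_x|a(c,x)|^4$.
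\end{lemma}

\begin{proof}
The function $m!\,\E e^{zS}$ is the permanent of $(e^{za(c,x)})$. Since $e^{1/6}-1<0.195$, it has no zero in $|z|\le1/(6\delta)$. On this disc $\log\E e^{zS}=\sum_{k\ge1}\kappa_kz^k/k!$ is therefore analytic, and its real part is at most $m/6$. Carath\'eodory's inequality gives $|\kappa_k|/k!\le(m/3)(6\delta)^k$. So the terms with $k\ge5$ contribute $O(m\delta^5)$ at $z=\ii$. As $\kappa_1=0$, it remains to show that $\kappa_k=Q_k+O(\delta^k)$ for $k=2,3,4$.

For partitions $\alpha,\beta$ of $\{1,\dots,k\}$, let $t(\alpha,\beta)$ be the sum of $\prod_{h=1}^ka(c_h,x_h)$ over all sequences $(c_h)$ constant on the blocks of $\alpha$ and all sequences $(x_h)$ constant on the blocks of $\beta$. Write $(m)_j$ for the falling factorial and $\nu$ for the M\"obius function of the partition lattice. Grouping the terms of $S^k$ by the pattern $\pi$ of equal indices, and inverting in the rows and in the columns, gives
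\[
\E S^k=\sum_{\alpha,\beta}t(\alpha,\beta)\sum_{\pi\le\alpha\wedge\beta}\frac{\nu(\pi,\alpha)\nu(\pi,\beta)}{(m)_{|\pi|}} .
\]
Here $|t(\alpha,\beta)|\le m^{|\alpha|+|\beta|}\delta^k$, and $t(\alpha,\beta)=0$ if either partition has a singleton block.

For $k=2,3$ only the one-block partitions remain, and we obtain
\[
\kappa_2=\frac m{m-1}\,Q_2,\qquad\kappa_3=\frac{m^2}{(m-1)(m-2)}\,Q_3 .
\]
For $k=4$, each of $\alpha,\beta$ is the one-block partition or one of the three pairings. The contributions are as follows.
\[
\begin{array}{l|c|c|c}
(\alpha,\beta)&\text{number}&t(\alpha,\beta)&\text{coefficient}\\\hline
\text{one block, one block}&1&\sum_{c,x}a^4&m^{-1}+O(m^{-2})\\
\text{one block, pairing}&3&\sum_c(\sum_xa^2)^2&-m^{-2}+O(m^{-3})\\
\text{pairing, one block}&3&\sum_xs(x)^2&-m^{-2}+O(m^{-3})\\
\text{equal pairings}&3&m^2Q_2^2&m^{-2}+3m^{-3}+O(m^{-4})\\
\text{different pairings}&6&O(m^4\delta^4)&O(m^{-4})
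\end{array}
\]
(The fourth coefficient is $1/(m)_2+2/(m)_3+1/(m)_4$.) Subtracting $3\kappa_2^2=3(1+2/m)Q_2^2+O(\delta^4)$ and using $Q_2=\E_xs$ gives $\kappa_4=Q_4+O(\delta^4)$. The bound on $|Q_4|$ follows from the triangle and Cauchy--Schwarz inequalities.
\end{proof}

\section{Dissection of the Integral}\label{S:split}

From now on we write $u_1,\dots,u_n$ for the row coordinates of $\theta$, $v_1,\dots,v_n$ for the column coordinates, and $w_1,w_2$ for the diagonal coordinates. We use two radii,
\[
r=n^{-0.49}\qquad\text{and}\qquad\rho=n^{-0.45}.
\]
The directions transverse to $\Lambda$ form the $2nK$-dimensional Euclidean space
\[
\cU=\Big\{\theta\in\cP^{\cL}:\sum_iu_i=\sum_jv_j=0\Big\},\qquad|\theta|^2=\sum_\ell|\theta_\ell|^2 .
\]
Let $\cB$ be the set of $\theta\in\cU$ with $|\theta_\ell|\le\rho$ for every line $\ell$.

\begin{defn}
A row $i_0$ is \emph{central} for $\theta\in\T^{\cL}$ if $\|u_i-u_{i_0}\|\le r/14$ for all but at most $n^{0.99}$ rows $i$. Central columns are defined in the same way. We partition $\T^{\cL}$ into
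\begin{align*}
R_A&=\Lambda+\cB,\\
R_B&=\{\theta\notin R_A:\theta\text{ has a central row and a central column}\},\\
R_C&=\T^{\cL}\setminus(R_A\cup R_B).
\end{align*}
\end{defn}

Let $\omega$ be the Euclidean volume of $\T$, and put
\[
\gamma=\frac{(2\pi/n)^{K/2}}\omega,\qquad G=n^K\gamma^{2n},\qquad Z=\int_{\cU}e^{-n|\theta|^2/2}\ud\theta=(2\pi/n)^{nK}.
\]
Lemma \ref{det}, which is independent of everything in between, shows that $|\log\gamma|=\tO(1)$.

\begin{prop}\label{tube}
We have $\displaystyle\int_{R_A}\Phi\ud\mu=\frac GZ\int_{\cB}\Phi(\theta)\ud\theta$.
\end{prop}

\begin{proof}
A nonzero $f\in\Gamma$ takes each value at most $K$ times, and its values differ by integers. So $|f|^2=\frac12\E_x\E_y(f(x)-f(y))^2\ge\frac12(1-K/N)\ge\frac14$, and nonzero elements of $2\pi\Gamma$ have norm at least $\pi$.

This makes the addition map $\Lambda\times\cB\to R_A$ injective. Indeed, suppose that $\theta,\theta'\in\cB$ differ by an element of $\Lambda$. Then $(u_i-u_i')-(u_1-u_1')$ lies in $2\pi\Gamma$ and has norm at most $4\rho$, so it is zero. Summing over $i$ gives $u=u'$. In the same way $v=v'$ and $w=w'$.

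The map $f\mapsto(f,\dots,f)$ multiplies lengths by $\sqrt n$, and its image is orthogonal to the sequences with sum zero. So if $\Lambda$ is identified with $\T^2$, the addition map has Jacobian $n^K$. By Proposition \ref{maxset}, the integral over $R_A$ equals $\omega^{-(2n+2)}n^K\omega^2\int_{\cB}\Phi$. Finally $n^K\omega^{-2n}=G/Z$.
\end{proof}

\section{Bounds Away from the Maximal Set}\label{S:far}

On $R_C$ a pointwise bound is enough.

\begin{lemma}\label{regC}
We have $\int_{R_C}|\Phi|\ud\mu\le Ge^{-n}$.
\end{lemma}

\begin{proof}
Let $\theta\in R_C$. By symmetry we may suppose that no row is central. Join rows $i$ and $i'$ when $\|u_i-u_{i'}\|>r/14$. This graph has minimum degree greater than $n^{0.99}$, so it contains $\lfloor n^{0.99}/2\rfloor$ disjoint edges. For each of these edges $ii'$, pair the cells $(i,j)$ and $(i',j)$ for $n-4$ columns $j$ in which neither cell is on a diagonal. At most $n^{1.99}\le\varepsilon N$ cells are used. Lemma \ref{switch}, with $C'$ empty, gives
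\[
|\Phi(\theta)|\le\exp\left(-\varepsilon\lfloor n^{0.99}/2\rfloor(n-4)r^2/196\right)\le\exp(-n^{1.005}).
\]
Since $|\log G|=\tO(n)$, the lemma follows.
\end{proof}

On $R_B$ there may be only one large coordinate. We must gain from it while keeping almost the exact Gaussian decay in the other coordinates, since a constant factor lost in that exponent would cost a factor exponential in $n$.

\begin{lemma}\label{regB}
We have $\int_{R_B}|\Phi|\ud\mu\le G\exp(-n^{0.08})$.
\end{lemma}

\begin{proof}
Fix a row $i_0$ and a column $j_0$, and consider the part of $R_B$ on which both are central. This set and $\Phi$ are invariant under $\Lambda$. We may therefore set $u_{i_0}=v_{j_0}=0$ and integrate over the other $2n$ coordinates with respect to Haar probability measure. We represent each $\theta_\ell$ by an element of $\cP$ of least norm.

Call a line \emph{small} if $|\theta_\ell|\le r/14$ and \emph{large} if $|\theta_\ell|>r$. At most $3n^{0.99}$ lines are not small. Some line has $|\theta_\ell|>\rho/2$, for otherwise subtracting the means of the $u_i$ and of the $v_j$ would show that $\theta\in R_A$. So the number $s$ of large lines satisfies $1\le s\le3n^{0.99}$.

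Assign to each large line a small row other than $i_0$, called its \emph{partner}, with different lines receiving different partners. Let $I$ be the set of rows that are neither large nor partners, and let $J$ be the set of columns that are not large. Then $i_0\in I$, $j_0\in J$ and $|I|+|J|\ge2n-2s$. Let $C'$ consist of the cells of $I\times J$ on neither diagonal, so that $N-|C'|\le4sn$.

We first extract the gain from the large lines. Two lines share at most one cell. Hence for each large line $\ell$ we can choose $\lfloor n/2\rfloor$ cells of $\ell$ whose other lines are all small, and pair them with $\lfloor n/2\rfloor$ cells of the partner of $\ell$ whose lines are all small. The chosen cells are distinct, lie outside $C'$, and number at most $sn\le\varepsilon N$. A cell is on at most four lines, so each pair $e,e'$ chosen for $\ell$ satisfies
\[
\|\theta_e-\theta_{e'}\|\ge|\theta_\ell|-7\cdot\frac r{14}\ge\frac{|\theta_\ell|}2 .
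\]
Since $\varepsilon\lfloor n/2\rfloor\big((s-1)r^2/4+\rho^2/16\big)\ge sn^{0.01}+n^{0.09}$, Lemma \ref{switch} gives
\begin{equation}\label{gain}
|\Phi(\theta)|\le\exp(-sn^{0.01}-n^{0.09})\max_{V'}|\Phi_{C',V'}(\theta)| .
\end{equation}

Next we bound the last factor. Fix $V'$. For $c=(i,j)\in C'$ we have $\theta_c=u_i+v_j$. Let $h$ be the mean of these polynomials over $C'$, and put $f_c=u_i+v_j-h$ for all $c=(i,j)\in I\times J$, so that $|f_c|\le4r$. Let $m_c$ be the mean of $f_c$ on $V'$. The real matrix $a(c,x)=f_c(x)-m_c$, indexed by $C'\times V'$, has zero row and column sums and entries of size $\tO(r)$. Its permutation sum differs from the one defining $\Phi_{C',V'}$ by a real constant. By Lemma \ref{perm},
\begin{equation}\label{rest}
|\Phi_{C',V'}(\theta)|\le\exp\big(-Q_2/2+\tO(Nr^4)\big),\qquad Nr^4=n^{0.04}.
\end{equation}
By Lemma \ref{basis},
\[
\frac1{|V'|}\sum_{x\in V'}a(c,x)^2\ge\E_x(f_c-m_c)^2-\frac{|V\setminus V'|}N\cdot4(K+1)^2|f_c|^2\ge\Big(1-\frac{16(K+1)^2s}n\Big)|f_c|^2 .
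\]
Let $\bar u$ and $\bar v$ be the means of the $u_i$ over $I$ and of the $v_j$ over $J$, and put
\[
\Sigma=\sum_{i\in I}|u_i-\bar u|^2+\sum_{j\in J}|v_j-\bar v|^2 .
\]
Expanding the square shows that $\sum_{c\in I\times J}|f_c|^2\ge(n-2s)\Sigma$, and the diagonal cells contribute at most $32nr^2$ to this sum. Therefore
\[
Q_2\ge\lambda\Sigma-32nr^2,\qquad\text{where }\lambda=n-17(K+1)^2s\ge n/2 .
\]
Together with \eqref{gain} and \eqref{rest}, this yields
\begin{equation}\label{pointB}
|\Phi(\theta)|\le\exp\left(-sn^{0.01}-n^{0.09}+n^{0.05}\right)e^{-\lambda\Sigma/2}.
\end{equation}

Finally we integrate \eqref{pointB} with $s,I,J$ fixed. In each of the $K$ orthonormal coordinates, the form $\sum_{i\in I}|u_i-\bar u|^2$ restricted to $u_{i_0}=0$ has determinant $1/|I|$. The same holds for $J$. The coordinates not appearing in $\Sigma$ range over a set of measure at most $1$. So the integral of $e^{-\lambda\Sigma/2}$ is at most
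\[
n^K\left(\frac{(2\pi/\lambda)^{K/2}}\omega\right)^{|I|+|J|-2}\le G\,\gamma^{|I|+|J|-2-2n}\left(\frac n\lambda\right)^{nK}=Ge^{\tO(s)} .
\]
There are $n^2$ choices of $(i_0,j_0)$, and for each $s$ there are at most $(2n+1)^{2s}$ choices of $(I,J)$. Hence
\[
\int_{R_B}|\Phi|\ud\mu\le Gn^2\sum_{s\ge1}\exp\left(\tO(s)-sn^{0.01}-n^{0.09}+n^{0.05}\right)\le G\exp(-n^{0.08}).\qedhere
\]
\end{proof}

\section{Estimates Near the Maximal Set}\label{S:near}

This section proves the following estimate.

\begin{prop}\label{regA}
We have $\displaystyle\frac1Z\int_{\cB}\Phi(\theta)\ud\theta=\left[1+\tO(n^{-1/4})\right]e^{-K-B/6}$.
\end{prop}

The function $\Phi$ is entire on the complexification of $\cU$, to which we extend $\langle\cdot,\cdot\rangle$ bilinearly. Put
\[
T(\theta)=\sum_i\E_xu_i^3+\sum_j\E_xv_j^3,
\]
and let $F(\theta)$ be the quantity $Q_4$ of Lemma \ref{perm} for the $N\times N$ matrix $a((i,j),x)=u_i(x)+v_j(x)$.

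\begin{lemma}\label{expand}
If $\theta$ lies in the complexification of $\cU$ and $|\theta_\ell(x)|\le\delta:=2(K+1)\rho$ for all $\ell\in\cL$ and $x\in V$, then
\[
\Phi(\theta)=\exp\Big(-\frac n2\sum_\ell\langle\theta_\ell,\theta_\ell\rangle-\frac{\ii n}6T(\theta)+\frac{F(\theta)}{24}+\tO(n^{-1/4})\Big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{perm} to $a(c,\cdot)=\theta_c-(w_1+w_2)/n$. This matrix has zero row and column sums and entries $O(\delta)$, and its permutation sum is $\sum_c\theta_c(\sigma(c))$. Each diagonal meets every row and every column once, and $\sum u_i=\sum v_j=0$. Hence, with $\eta\in\{0,1\}$ the number of cells on both diagonals,
\[
Q_2=n\sum_\ell\langle\theta_\ell,\theta_\ell\rangle-\langle w_1,w_1\rangle-\langle w_2,w_2\rangle+2(\eta-1)\langle w_1,w_2\rangle=n\sum_\ell\langle\theta_\ell,\theta_\ell\rangle+O(\delta^2).
\]
Setting $w_1=w_2=0$ changes $a(c,\cdot)$ by $O(\delta)$ for at most $2n$ cells, and by $O(\delta/n)$ for the others. It therefore changes $Q_3$ by $O(n\delta^3)$ and $Q_4$ by $O(n\delta^4)$. After this change $Q_4=F(\theta)$, and $Q_3=nT(\theta)$ because the mixed terms sum to zero. Finally $n\delta^3=\tO(n^{-0.35})$ and $N\delta^5=\tO(n^{-1/4})$.
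\end{proof}

The term $T$ causes the cancellation that produces the factor $e^{-B/6}$. When $K$ is large this factor can be far smaller than the error $n^{-1/4}$, so we cannot simply integrate the expansion. We first move the contour so as to cancel $T$.

Let $\Pi$ be the orthogonal projection from functions on $V$ onto $\cP$. Define a quadratic map $\xi:\cU\to\cU$ as follows. Its $i$th row coordinate is
\[
-\frac16\Big(\Pi(u_i^2)-\frac1n\sum_{i'}\Pi(u_{i'}^2)\Big),
\]
its column coordinates are formed from $v$ in the same way, and its diagonal coordinates are zero. Write $\xi'$ for its derivative. For $0\le t\le1$ put
\[
\Psi_t(\theta)=\Phi\big(\theta+\ii t\xi(\theta)\big)\det\big(I+\ii t\xi'(\theta)\big).
\]
For $f\in\cP$, let $A_f$ be the symmetric operator $g\mapsto\Pi(fg)$ on $\cP$, whose norm is at most $(K+1)|f|$. Let
\[
X(\theta)=\sum_i\tr A_{u_i}^2+\sum_j\tr A_{v_j}^2 .
\]

\begin{lemma}\label{shifted}
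For $\theta\in\cB$ and $0\le t\le1$, the operator $\xi'(\theta)$ has norm $\tO(\rho)$, and
\begin{equation}\label{psi}
\Psi_t(\theta)=\exp\Big(-\frac n2|\theta|^2-\frac{\ii(1-t)n}6T+\Big(\frac{t^2}2-3t\Big)n|\xi|^2+\frac{t^2}{18}X+\frac F{24}+\tO(n^{-1/4})\Big),
\end{equation}
where $T,\xi,X,F$ are evaluated at $\theta$. In particular, for some $L=\tO(1)$ with $L\ge1$,
\begin{equation}\label{envelope}
|\Psi_t(\theta)|\le e^{-n|\theta|^2/2}H(\theta),\qquad H(\theta)=\exp\Big(L+Ln\sum_i|u_i|^4+Ln\sum_j|v_j|^4\Big).
\end{equation}
\end{lemma}

\begin{proof}
The coordinates of $\xi$ are $\tO(\rho^2)$ on $V$, so Lemma \ref{expand} applies to $z=\theta+\ii t\xi$. Both $\theta$ and $\xi$ lie in $\cU$, and so the definition of $\xi$ gives
\[
\sum_\ell\langle\theta_\ell,\xi_\ell\rangle=-\frac T6,\qquad\sum_\ell\E_x\,\theta_\ell^2\,\xi_\ell=-6|\xi|^2 .
\]
It follows that
\[
\sum_\ell\langle z_\ell,z_\ell\rangle=|\theta|^2-\frac{\ii t}3T-t^2|\xi|^2,\qquad
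T(z)=T-18\ii t|\xi|^2+\tO(n\rho^5),\qquad F(z)=F+\tO(n^2\rho^5).
\]

We turn to the determinant. Let $A$ be the block diagonal operator on $\cP^n$ with blocks $A_{u_i}$, and let $P$ be the orthogonal projection onto the sequences with sum zero. The row block of $\xi'$ is $-\frac13PAP$, which has norm $\tO(\rho)$. Since $f\mapsto A_f$ is linear, $\tr(PAP)=(1-1/n)\sum_i\tr A_{u_i}=0$. Since $I-P$ has rank $K$, we also have $\tr\big((PAP)^2\big)=\tr A^2+\tO(\rho^2)$. The column block is treated in the same way, and the other blocks vanish. Expanding the logarithm of the determinant gives
\[
\det(I+\ii t\xi')=\exp\Big(\frac{t^2}{18}X+\tO(\rho^2+n\rho^3)\Big).
\]
These formulas and Lemma \ref{expand} prove \eqref{psi}.

By Lemmas \ref{basis} and \ref{perm}, both $|F|$ and $n|\xi|^2$ are $\tO(n\sum|u_i|^4+n\sum|v_j|^4)$. Also $\tr A_f^2\le K(K+1)^2|f|^2$ and $|f|^2\le1/n+n|f|^4$. As $T$ is real, \eqref{envelope} follows.
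\end{proof}

For the rest of this section, $\PB$ and $\E$ refer to the Gaussian probability measure $Z^{-1}e^{-n|\theta|^2/2}\ud\theta$ on $\cU$.

\begin{lemma}\label{typical}
There is a set $\cG\subset\{\theta\in\cU:\max_\ell|\theta_\ell|<\rho/2\}$ such that $\PB(\cG)\ge1-\exp(-n^{0.09})$,
\begin{equation}\label{tail}
\E\big[1_{\cB\setminus\cG}\,H\big]\le\exp(-n^{0.08}),
\end{equation}
and, for all $\theta\in\cG$,
\begin{equation}\label{const}
\frac F{24}-\frac52n|\xi|^2+\frac X{18}=-K-\frac B6+\tO(n^{-1/4}).
\end{equation}
\end{lemma}

\begin{proof}
We may write $\sqrt n\,u_i=g_i-\bar g$, where $g_1,\dots,g_n$ are independent standard Gaussian vectors in $\cP$ and $\bar g$ is their mean. The columns have an independent representation of the same kind, and $\sqrt n\,w_1,\sqrt n\,w_2$ are further independent standard Gaussians.

Outside an event of probability $O(nK)\exp(-n^{0.096}/2)$, all coordinates of these Gaussians in the basis $p_k$ have modulus at most $n^{0.048}$. This implies $\max_\ell|\theta_\ell|<\rho/2$. Conditioned on these bounds, the $g_i$ are still independent, and their moments of degree at most $4$ change by $O(1/n)$. Consider a monomial of degree at most $4$ in the $K$ coordinates. By Hoeffding's inequality, its average over $g_1,\dots,g_n$ is within $n^{-1/4}$ of its mean, except with probability $2\exp(-n^{0.116}/2)$. When this holds for all such monomials, the coordinates of $\bar g$ are $O(n^{-1/4})$, so subtracting $\bar g$ changes each average by $O(n^{-1/4})$.

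For fixed $\theta$, let $f=\sqrt n\,u_i$ and $g=\sqrt n\,v_j$ with $i,j$ uniform and independent, and write $\E'$ for the average over $i,j$. We have found a set $\cG$ of the required probability on which all moments of degree at most $4$ of the coordinates of $f$ and of $g$ are within $O(n^{-1/4})$ of the standard Gaussian moments. By definition,
\begin{align*}
F&=\E'\E_x(f+g)^4-3\,\E'|f+g|^4-3\Var_x\big(\E'(f(x)+g(x))^2\big),\\
36n|\xi|^2&=\E'\big|\Pi(f^2)-\E'\Pi(f^2)\big|^2+\E'\big|\Pi(g^2)-\E'\Pi(g^2)\big|^2,\\
X&=\E'\tr A_f^2+\E'\tr A_g^2 .
\end{align*}
By Lemma \ref{basis}, these are polynomials of bounded degree in those moments, with $\tO(1)$ terms and with coefficients $\tO(1)$. Up to an error $\tO(n^{-1/4})$, we may therefore evaluate them as though $f$ and $g$ were independent standard Gaussians.

Put $R(x)=\sum_kp_k(x)^2$, so that $\E_xR=K$ and $f(x)+g(x)$ has variance $2R(x)$. The Gaussian value of $F$ is
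\[
12\,\E_xR^2-12(K^2+2K)-12(\E_xR^2-K^2)=-24K .
\]
Put $t_{abc}=\E_x\,p_ap_bp_c$, and let $f_a$ be the coordinates of $f$. The $c$th coordinate of $\Pi(f^2)$ is $\sum_{a,b}t_{abc}f_af_b$, which has variance $2\sum_{a,b}t_{abc}^2$. So the Gaussian value of $n|\xi|^2$ is $4B/36=B/9$. Also $\tr A_f^2=\sum_{b,c}(\sum_at_{abc}f_a)^2$, so the Gaussian value of $X$ is $2B$. Since $-\frac5{18}+\frac19=-\frac16$, this proves \eqref{const}.

For \eqref{tail}, the Cauchy--Schwarz inequality reduces us to showing that $\E[1_{\cB}H^2]\le e^{\tO(1)}$. The vector $\bar g$ is independent of $u$, and $|\bar g|\le1$ with probability at least $1/2$. If $|\bar g|\le1$ and $|u_i|\le\rho$, then $|g_i|\le2n^{0.05}$ and $n|u_i|^4\le8(|g_i|^4+1)/n$. Therefore
\[
\E\Big[1_{\{\max_i|u_i|\le\rho\}}\,e^{2Ln\sum_i|u_i|^4}\Big]\le2e^{16L}\Big(\E\big[1_{\{|g_1|\le2n^{0.05}\}}\,e^{16L|g_1|^4/n}\big]\Big)^n .
\]
In the last expectation the exponent is at most $1$ wherever the indicator is nonzero. That expectation is thus at most $1+O(LK^2/n)$, and the right side is at most $e^{\tO(1)}$. The columns are independent of the rows and obey the same bound.
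\end{proof}

\begin{proof}[Proof of Proposition \ref{regA}]
Let $\chi(\theta)$ be the function of $\max_\ell|\theta_\ell|$ that equals $1$ up to $\rho/2$, equals $0$ from $\rho$ on, and is linear in between. It is Lipschitz with constant $2/\rho$ and is supported in $\cB$. On $\cG$ it equals $1$ and has zero gradient. Since $\Psi_0=\Phi$, the bounds \eqref{envelope} and \eqref{tail} give
\[
\frac1Z\int_{\cB}\Phi=\frac1Z\int\chi\Psi_0+O\big(e^{-n^{0.08}}\big).
\]

On $\cB$ we have the identity
\[
\partial_t\Psi_t=\operatorname{div}\left(\ii\,\Psi_t\,(I+\ii t\xi')^{-1}\xi\right).
\]
To check it, write $z=\theta+\ii t\xi$ in orthonormal coordinates on $\cU$, and let $W$ be the adjugate of the Jacobian matrix $z'=I+\ii t\xi'$. Piola's identity says that $\sum_j\partial_jW_{jk}=0$. As $\Phi$ is holomorphic, the right side is therefore
\[
\sum_{j,k}W_{jk}\,\partial_j\big(\Phi(z)\,\partial_tz_k\big)=\det z'\,\sum_k(\partial_k\Phi)(z)\,\partial_tz_k+\Phi(z)\tr(W\partial_tz'),
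\]
which equals $\partial_t\Psi_t$ by Jacobi's formula.

Multiply the identity by $\chi$ and integrate by parts. On $\cB$ the operator $(I+\ii t\xi')^{-1}$ has norm at most $2$, and $|\nabla\chi|\,|\xi|=\tO(\sqrt n\,\rho)$. The gradient of $\chi$ vanishes outside $\cB\setminus\cG$. So \eqref{envelope} and \eqref{tail} give
\[
\left|\frac{\mathrm d}{\mathrm dt}\,\frac1Z\int\chi\Psi_t\right|\le ne^{-n^{0.08}}\qquad(0\le t\le1).
\]
We may thus replace $\Psi_0$ by $\Psi_1$, and then use \eqref{tail} once more to discard $\cB\setminus\cG$. At $t=1$ the term $T$ is absent from \eqref{psi}, and \eqref{const} yields
\[
\frac1Z\int_{\cB}\Phi=\frac1Z\int_{\cG}\Psi_1+O\big(ne^{-n^{0.08}}\big)=\left[1+\tO(n^{-1/4})\right]e^{-K-B/6}+O\big(ne^{-n^{0.08}}\big).
\]
The last term is absorbed in the relative error because $K+B/6=\tO(1)$.
\end{proof}

\section{The Lattice Determinant}\label{S:det}

\begin{lemma}\label{det}
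The Gram determinant of $b_1,\dots,b_K$ is $D$. Consequently $G=n^K\big((2\pi n)^KD\big)^{-n}$ and $|\log\gamma|=O(K^2\log n)$.
\end{lemma}

\begin{proof}
The discrete Chebyshev polynomial of degree $k$ is orthogonal on $V$ to all polynomials of lower degree. It has leading coefficient $(2k)!/(k!)^2$ and mean square $\prod_{j=1}^k(N^2-j^2)/(2k+1)$ on $V$; see \cite[\S2.8]{szego}. The leading coefficient of $b_k$ is $1/k!$. So the component of $b_k$ orthogonal to $b_1,\dots,b_{k-1}$ is $k!/(2k)!$ times this polynomial, and its squared norm is the $k$th factor of $D$. This proves the first assertion.

It follows that $\omega=(2\pi)^K\sqrt D$ and $\gamma^{-2}=(2\pi n)^KD$. The logarithm of each factor of $D$ is $O(K\log n)$, which gives the bound on $\log\gamma$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only finitely many pairs $(n,K)$ are excluded by assuming that $n$ is large, so we may make that assumption. By \eqref{inv}, Propositions \ref{tube} and \ref{regA}, and Lemmas \ref{regC} and \ref{regB},
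\[
\frac{M_K(n)}{N!}=G\left(\left[1+\tO(n^{-1/4})\right]e^{-K-B/6}+O\big(e^{-n^{0.08}}\big)\right).
\]
By Lemma \ref{basis}, $B=B_K+\tO(n^{-2})$ and $K+B/6=\tO(1)$. So the right side is $[1+O(n^{-1/5})]\,Ge^{-K-B_K/6}$, and Lemma \ref{det} supplies the value of $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
For $K=1$ every $n$ is admissible, $B_1=0$, and $2\pi nD=(\pi n^5/6)(1-n^{-4})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
We have seen that admissibility is necessary. Choose an absolute constant $n_1$ beyond which the error term in Theorem \ref{main} is less than $1/2$ in modulus, and put $C=\max\{n_1,e^{1000}\}$. If $n\ge C^K$ is $K$-admissible, the theorem applies and gives $M_K(n)>0$.

For the last assertion we evaluate at $-1$, as Boyd \cite{boyd} does for polynomials with coefficients $\pm1$. Suppose that a $K$-multimagic square of odd order $n>1$ exists, with entries $V$. Let $f_i(z)$ be the sum of $z^x$ over the entries $x$ of row $i$. Each difference $f_i-f_j$ vanishes at $1$ together with its first $K$ derivatives, so it is divisible by $(z-1)^{K+1}$ in $\Z[z]$. The integers $f_i(-1)$ are therefore congruent modulo $2^{K+1}$. They lie in $[-n,n]$, and they are not all equal because their sum is $\sum_{x\in V}(-1)^x=1$. Hence $n\ge2^K$.

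For $K\ge2$, Bertrand's postulate provides an odd prime $n$ with $2^{K-1}<n<2^K$. It is $K$-admissible, yet it is not the order of a $K$-multimagic square. If $C<2$, then $n\ge C^K$ for large $K$, so $C$ does not have the stated property.
\end{proof}

\section{Conclusion}

The outline of the argument is that of \cite{montgomery}: express the count as a return probability, find the maximal set of the characteristic function, and integrate over a tube around it. For block designs with a fixed number of points, the walk has independent steps and fixed dimension, and the Gaussian approximation gives the whole answer. For magic squares the number of steps is only about the square of the dimension. The fourth and third cumulants then survive, as the factors $e^{-K}$ and $e^{-B_K/6}$.

The results are asymptotic. We have not computed the constant $C$, and the proof says nothing about any particular small order. It would be interesting to know whether every admissible $n\ge(2+o(1))^K$ is the order of a $K$-multimagic square. Pandiagonal squares and magic cubes are natural further cases. The former have a larger maximal set, and the latter require cumulants beyond the fourth.

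\end{document}
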